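# Tracy–Widom fluctuations and exact curvature for first-passage percolation at the edge of the percolation cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider standard undirected first-passage percolation on $\mathbb Z^2$ with i.i.d. weights whose minimum value has probability above the oriented percolation threshold. The limit shape then has a flat edge. For a class of laws that includes all such finitely supported laws and the chemical distance, we prove Tracy–Widom and Airy$_2$ fluctuations in directions approaching the end of the flat edge. We also determine how the shape bends there: quadratically with an explicit constant if the law has a gap above its minimum, and with exponent three if it has a positive density. In the second case the fluctuations converge to the transitional process that Derbyshev and Povolotsky found in the generalized TASEP.

## 1. Introduction

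Rotate $\mathbb Z^2$ so that its sites are the pairs $(x,n)$ with $x+n$ even, and its edges join $(x,n)$ to $(x\pm1,n+1)$. We call $n$ the *level*. The edges carry i.i.d. weights $t_e\in[1,\infty]$, and an edge is *open* if $t_e=1$. Throughout,
$$p:=\mathbb P(t_e=1)\in(\vec p_c,1),$$
where $\vec p_c$ is the critical probability of oriented bond percolation.

Let $T(z,z')$ be the usual undirected passage time, and let $T(x,n)$ be the passage time from the origin to $(x,n)$. Weights in $\{1,\infty\}$ give the chemical distance of bond percolation.

Put $H_x=\{x,x-2,\dots\}$. Let $r_n$ be the rightmost point of level $n$ reached from $H_0\times\{0\}$ by an open upward path. There are constants $\alpha=\alpha(p)\in(0,1)$ and $\sigma=\sigma(p)>0$ with $(r_n-\alpha n)/\sqrt n\Rightarrow\mathcal N(0,\sigma^2)$ [Du, Ku].

The time constant $\mu$ satisfies $\mu(x,1)=1$ for $|x|\le\alpha$. These directions form the *percolation cone*, and they give the flat edge. The bending of the limit shape beyond the cone is measured by
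$$g(\delta)=\mu(\alpha+\delta,1)-1 .$$

### Previous results

**Shape.** Durrett and Liggett [DL] found the flat edge. Marchand [Mar] proved that $g(\delta)>0$ for $\delta>0$, and Auffinger and Damron [AD] proved that $g(\delta)=o(\delta)$. A preprint of Zhang [Z, Theorem 4] asserts $g(\delta)\ge\delta^{2+o(1)}$ for all laws with an exponential moment. For the chemical distance, the shape is known in the limit $p\to1$ [BEGG]. The recent preprint [O] proves strict convexity for exponential weights, which have no percolation cone.

**Fluctuations.** Tracy–Widom fluctuations are a central conjecture for planar first-passage percolation [ADH]. For general weights they are known in *directed* models near an axis [BS, BM], in $n\times k$ rectangles with $k$ up to about $n^{3/7}$.

The edge of a flat piece has been analysed in exactly solvable directed models, by Vető [Ve] and by Ransford, Vető and Virág [RVV]. The latter propose a universality class for such transitions, based on the Brownian web distance [VV]; see also [Be]. For oriented percolation itself, the rightmost paths converge to the Brownian web [SaS], and two nearby values of $p$ give sticky webs [ScS].

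To my knowledge, no Tracy–Widom limit was known for undirected i.i.d. first-passage percolation on $\mathbb Z^2$ with a fixed weight law, along any sequence of endpoints.

### New results

Define
$$F(\varepsilon)=\mathbb P(1<t_e\le1+\varepsilon),\qquad q(u)=\min\big(2,\ \inf\{\varepsilon>0:F(\varepsilon)\ge u\}\big),\qquad a=q(0+).$$
The *gap condition* is that either $a=2$, or $a>0$ and $\mathbb P(t_e=1+a)>0$. It holds for finitely supported laws, for integer weights, and for the chemical distance, where $a=2$.

**Theorem 1.** Assume the gap condition. There is a constant $C$ such that the following holds. Let $k=k_n\to\infty$ with $k\le n^{3/7}(\log n)^{-C}$. Put $k(u)=k+2uk^{2/3}$, and let $x(u)$ be a site of level $n$ nearest to $\alpha n+2\sigma\sqrt{nk(u)}$. Then
$$\frac{n+a\,k(u)-T(x(u),n)}{a\,k^{1/3}}\Longrightarrow\mathcal A(u)$$
in finite-dimensional distributions, where $\mathcal A$ is the stationary Airy$_2$ process. In particular, the one-point limit is GUE Tracy–Widom. If infinite weights are allowed, we condition on the passage times involved being finite.

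**Theorem 2.** There is a constant $C$ such that, with $\Lambda_\delta=\log^C(1/\delta)$, for every $A$ and as $\delta\downarrow0$,
$$(1-o(1))\,q(\delta/\Lambda_\delta)\frac{\delta^2}{4\sigma^2}\ \le\ g(\delta)\ \le\ (1+o(1))\,q(\delta\Lambda_\delta)\frac{\delta^2}{4\sigma^2}+O(\delta^A).$$
In particular, $g(\delta)/\delta^2\to a/(4\sigma^2)$ for every law. If $F(\varepsilon)=\varepsilon^{d+o(1)}$ with $0<d<\infty$, then $g(\delta)=\delta^{2+1/d+o(1)}$. Under the gap condition, $g(\delta)=a\delta^2/(4\sigma^2)+O(\delta^3\Lambda_\delta)$.

Thus the bound asserted in [Z] holds when $a>0$, but is false in general.

The *excess* of a path is its passage time minus its gain in level. An upward step contributes $t_e-1$ and a downward step contributes $t_e+1\ge2$. The *front* $R_N(s)$ is the largest $x$ such that some path within levels $0,\dots,N$ joins $H_0\times\{0\}$ to $(x,N)$ with excess at most $s$.

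**Theorem 3.** Suppose $F(\varepsilon)\sim f\varepsilon$ as $\varepsilon\downarrow0$, with $0<f<\infty$. The right derivative $\alpha'$ of $\alpha(\cdot)$ at $p$ exists and lies in $[2,\infty)$, and
$$\frac1{\sigma\sqrt N}\left(R_N\Big(\frac{\sigma r}{f\alpha'\sqrt N}\Big)-\alpha N\right)\Longrightarrow\mathcal X(r),\qquad r>0,$$
in finite-dimensional distributions. Here $\mathcal X=\mathcal X_{\mathcal A_2\to\mathcal N}$ is the transitional process of [DP], defined there by explicit Fredholm determinants.

No moment assumptions are needed. The direction in Theorem 1 varies with $n$, and the fixed-direction conjecture remains open.

### The idea

In the generalized TASEP of Derbyshev and Povolotsky [DP], particles near the jamming limit stick into giant clusters. Each cluster diffuses like a single particle. As the number of clusters grows, the fluctuations cross over from Gaussian to Tracy–Widom.

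We regard the fronts $R_n(s)$ as particles with label $s$. For one special weight structure this system is exactly the generalized TASEP (Section 7). In standard first-passage percolation the fronts again stick together, and each cluster moves like the right edge of oriented percolation.

Under the gap condition there is one cluster for each label interval of length $a$, and we couple the clusters to reflected Brownian motions. With a density, the clusters split at the transitional rate of [DP]. A Schütz-type determinant, like the one from which [DP] starts, then identifies the limit.

The use of strong approximation to reach Brownian last passage percolation follows [BS, BM, KT]. The main work is to extract independent noises from fronts that live in one environment.

## 2. Inputs

The letters $c,C$ denote positive constants. The symbol $\Lambda$ denotes a power $(\log N)^C$ that may change from line to line. An event holds *w.o.p.* if its probability is $1-O(N^{-A})$ for every $A$. A site *percolates* if an infinite open upward path starts there.

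**(I1) Oriented percolation [Du].** We have $r_n/n\to\alpha=\inf_n\mathbb Er_n/n$, almost surely and in $L^1$. If the upward cluster of the origin reaches level $n$, its rightmost point there is $r_n$. The probability that this cluster reaches level $n$ but is finite is at most $Ce^{-cn}$. The probability that none of $m$ given sites of one level percolates is at most $Ce^{-cm}$.

**(I2) Strong approximation.** One can couple $(r_n)$ with a Brownian motion $W$ so that
$$\mathbb P\Big(\max_{n\le N}|r_n-\alpha n-\sigma W(n)|>C\log N+y\Big)\le Ce^{-cy}.$$

Indeed, Kuczek [Ku] shows that, given that the origin percolates, the points $(r_n,n)$ that percolate have i.i.d. increments. These increments have exponential tails. To see this, start a cluster at the current right edge and restart whenever it dies. By (I1), the number of failures is geometric and each has an exponential tail. The same argument controls the initial delay without conditioning. The claim now follows from the Komlós–Major–Tusnády inequality for renewal-reward sums with exponential moments [BSh, Corollary 1].

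**(I3) Brownian last passage percolation.** For independent Brownian motions $W^j$, let
$$\mathcal L_k=\max_{0=s_0\le\dots\le s_{k+1}=1}\ \sum_{j=0}^k\big(W^j(s_{j+1})-W^j(s_j)\big).$$
This has the law of the top eigenvalue of a GUE matrix of size $k+1$ [Ba]. Hence $\mathbb P(|\mathcal L_k-2\sqrt k|>y)\le Ce^{-cy^2}$, uniformly in $k$.

If $k\to\infty$ and $j_i=k+2u_ik^{2/3}+o(k^{2/3})$, then $k^{1/6}(\mathcal L_{j_i}-2\sqrt{j_i})\Rightarrow\mathcal A(u_i)$ jointly. This is a special case of the locally uniform convergence to the directed landscape [DOV].

**(I4) Time constant [CT, AP].** Let $z^*$ be the point nearest to $z$ in the infinite unoriented open cluster. Then $\|T(z_1^*,z_2^*)\|_2\le C|z_1-z_2|$, and $\mu$ is the norm given on sites by $\mu(z)=\inf_m\mathbb ET(0^*,(mz)^*)/m$. For bounded weights this is the usual time constant of the shape theorem.

## 3. Buffered dynamics

Let $L$ be an odd integer nearest to $\log^3N$, and put $\ell=2L+6$. For a nonempty set $B$ of sites of level $n$, bounded above, call $\max B$ its *top* and define
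$$\Phi_n(B)=\{y:\ (x,n)\text{ and }(y,n+1)\text{ are joined by an open edge for some }x\in B\}\ \cup\ H_{\max B-L}.$$
We call the added half-line the *buffer*. Equivalently, we allow *slides*: moves from $(x,n)$ to $(y,n+1)$ with $y\le x-L$.

The map $\Phi_n$ is monotone and preserves unions. Write $\Phi^m$ for $m$ successive steps, and put $S_m=\max\Phi^m(H_0)$. Call $B$ *full* if it contains $H_{\max B-\ell/2}$. All the processes in Sections 4 and 7 take values in full sets.

The *shape* of $B$ is $B-\max B$. Its *window* consists of the $L+1$ upward edges from the sites $x$ with $\max B-L<x\le\max B$. The states of these edges, read from the top, form a *word*. The shape and the word determine the next shape and the increment of the top.

Let $\mathcal G$ be the following event: for every site $(x,n)$ with $|x|\le N^2$ and $0\le n\le N$, some open upward path $\gamma$ from level $0$ to level $N$ satisfies $x-L<\gamma(n)\le x$.

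This event holds w.o.p. Split the interval into $c\sqrt L$ blocks of $c\sqrt L$ sites. By (I1), each block contains a site joined to level $0$, except with probability $Ce^{-c\sqrt L}$. Given the edges below level $n$, one of these sites percolates, with the same exceptional probability.

**Lemma 4 (removing slides).** Let $\pi$ go from $H_0\times\{0\}$ to $(x,m)$, where $m\le N$. Suppose it passes from each level $n$ to level $n+1$ either by a lattice path within these two levels, or by a slide starting in $[-N^2,N^2]$. On $\mathcal G$, there is a lattice path within levels $0,\dots,m$ from $H_0\times\{0\}$ to some $(x',m)$ with $x'\ge x$, which consists of open upward steps and some of the lattice steps of $\pi$.

*Proof.* Let the first slide go from $(x_1,n)$ to $(y,n+1)$, and take the path $\gamma$ that $\mathcal G$ provides for $(x_1,n)$. Then $\gamma(n)\le x_1$ and $\gamma(n+1)\ge y$.

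By planarity, either $\gamma(0)\in H_0$ or $\pi$ meets $\gamma$ before the slide. After the slide, $\pi$ either meets $\gamma$ or ends to its left, because slides cannot cross $\gamma$ from left to right. Replace the part of $\pi$ in between by a piece of $\gamma$. Repeat with the next remaining slide. ∎

In particular, $S_n=r_n$ for all $n\le N$ on $\mathcal G$. By (I2), every fixed $L^j$ norm of $S_n-\alpha n-\sigma W(n)$ is at most $\Lambda$.

For functions $h^0,h^1,\dots$ on $\{0,\dots,N\}$, put
$$\Gamma_k(h)=\max_{0=n_0\le\dots\le n_{k+1}=N}\ \sum_{j=0}^k\big(h^j_{n_{j+1}}-h^j_{n_j}\big).$$
Applying (I2) to each of $N+1$ independent copies $S^j$ of $S$ gives a coupling in which, w.o.p.,
$$|\Gamma_k(S)-\alpha N-\sigma\sqrt N\,\mathcal L_k|\le\Lambda(k+1)\qquad\text{for all }k\le N.\tag{1}$$

**Lemma 5 (coalescence).** Drive all initial shapes by the same i.i.d. words. With probability at least $c$, they all coincide after $m=\lceil L/\alpha\rceil$ steps. Hence the expected time $\tau(B,B')$ until two shapes coincide is at most $\tau_*:=C\ell$.

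*Proof.* Consider the event that $\mathcal G$ holds, the origin percolates, and its cluster has width at least $L+1$ at level $m$. On survival the width is asymptotic to $2\alpha m$, so this event has probability at least $c$. On it, $\Phi^i(\{0\})$ and $\Phi^i(H_0)$ have the same top $r_i$ for all $i\le m$.

We check that each $y\in\Phi^m(H_0)$ belongs to $\Phi^m(\{0\})$. If $y$ is reached using a slide, the slide can be started from the common top. Otherwise $y$ is reached by an open path from $H_0$. If $y$ is not to the left of the origin's cluster, this path meets the cluster. If $y$ is to its left, then $y\le r_{m-1}-L$, so $y$ lies in the buffer.

By monotonicity, all sets with top $0$ read the same words and have the same image after $m$ steps. The words read by the process started from $H_0$ are i.i.d., which proves the lemma. ∎

**Lemma 6 (corrected position).** The limit
$$V(B)=\lim_{m\to\infty}\mathbb E\big[\max\Phi^m(B)-\max\Phi^m(H_0)\big]$$
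exists and has the following properties.

(a) $V$ is increasing, $V(B+x)=V(B)+x$, and $V(H_x)=x$. So $\max B-\ell/2\le V(B)\le\max B$ for full $B$.

(b) $\mathbb EV(\Phi B)=V(B)+v$, where $v=\mathbb EV(\Phi H_0)$.

(c) If $y>\max B$, then $V(B\cup\{y\})\ge V(B)+2$.

*Proof.* Drive the two processes by the same words. The increments of their tops are bounded and agree after coalescence. So the limit exists, and (a) and (b) follow.

Part (c) is Durrett's argument [Du]. Since $\Phi$ preserves unions,
$$\max\Phi^m(B\cup\{y\})-\max\Phi^m(B)=\big(\max\Phi^m\{y\}-\max\Phi^m(B)\big)^+.$$
The right side decreases when $B$ is enlarged to $H_{y-2}$. Hence the gain in $V$ is at least $V(H_y)-V(H_{y-2})=2$. ∎

If $\max B>\max B^-$ and both sets evolve in the same environment, then
$$\operatorname{Var}\big(V(\Phi B)-V(\Phi B^-)\big)\ge4p(1-p).\tag{2}$$
Indeed, opening the right-going edge at the top of $B$ adds a new top to $\Phi B$ and does not affect $\Phi B^-$.

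## 4. Comparison with Brownian last passage percolation

The constants in this section depend only on $p$.

**Proposition 7.** Let $0<\varepsilon\le2$ and $\beta=\mathbb P(1<t_e<1+\varepsilon)$. There is a coupling in which, w.o.p., for all $k\le N$,
$$R_N(\varepsilon k)\le\alpha N+\sigma\sqrt N\,\mathcal L_k+\Lambda(k+1+\beta N).$$

*Proof.* Call an edge *light* if $1<t_e<1+\varepsilon$. A *defect* is a downward step, or an upward step with $t_e\ge1+\varepsilon$. A path of excess at most $\varepsilon k$ has at most $k$ defects.

For $0\le j\le N$, we define sets $E^j_n$ with tops $U^j_n$. Start from $E^j_0=H_{j\ell}$. In increasing order of $j$, obtain $E^j_{n+1}$ by shifting $\Phi_n(E^j_n)$ to the right by the least nonnegative multiple of $\ell$ such that:

1. the shift is nonzero if the window of $E^j_n$ contains a light edge;
2. $U^j_{n+1}\ge U^{j-1}_{n+1}+\ell$, when $j\ge1$.

After a nonzero shift the new set contains $H_{U^j_n+1}$. So in every case it contains $\Phi_n(E^j_n)$.

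*Domination.* We claim that a path from $H_0\times\{0\}$ that has made exactly $j$ defects when it first reaches level $n$ is then in $E^j_n$. Suppose it makes $i$ further defects before first reaching level $n+1$.

- If $i=0$, it makes one open or light step. Open steps are covered by $\Phi_n$. Light steps in the window are covered by rule 1, and those outside the window end in the buffer.
- If $i\ge1$, it makes at most $2i+1$ steps. It ends at a point at most $U^{j+i}_n-i\ell+2i+1\le U^{j+i}_n-L$, which belongs to $E^{j+i}_{n+1}$.

This proves the claim. After first reaching level $N$, the path gains at most $2$ for each further defect. Thus $R_N(\varepsilon k)\le U^k_N$.

*Independence.* By rule 2, the windows at time $n$ are disjoint. Their locations depend only on edges below level $n$. So the weights read in all the windows are i.i.d.

Shifts do not change shapes. Hence the increments of $U^j$, with the shifts removed, form independent copies $S^j$ of $S$.

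Let $I^j_n$ count the times before $n$ at which window $j$ contains a light edge, and put $\hat S^j=S^j+\ell I^j$. At time $0$, and whenever rule 2 forces an extra shift, we have $U^j\le U^{j-1}+2\ell$. Using the last such time gives
$$U^j_t\le\max_{s\le t}\big(U^{j-1}_s+2\ell+\hat S^j_t-\hat S^j_s\big).$$
Therefore $U^k_N\le\Gamma_k(S)+\ell\,\Gamma_k(I)+2\ell k$.

Each of the at most $(N+1)^k$ sums defining $\Gamma_k(I)$ consists of $N$ independent indicators of mean at most $\ell\beta$. The exponential Markov inequality gives $\Gamma_k(I)\le2\ell\beta N+(k+1)\log^2N$ for all $k\le N$, w.o.p. Now apply (1). ∎

**Proposition 8.** Let $0<\varepsilon\le2$. Put $b=F(\varepsilon)$ if $\varepsilon<2$, and $b=p^3$ if $\varepsilon=2$. If $b>0$, there is a coupling in which, w.o.p., for all $k\le N$,
$$R_N(\varepsilon k)\ge\alpha N+\sigma\sqrt N\,\mathcal L_k-\Lambda(k+1)/b.$$

*Proof.* **The fronts.** Define a *cheap move* from $(x,n)$ as follows. If $\varepsilon<2$, it is the step to $(x+1,n+1)$, available when its weight lies in $(1,1+\varepsilon]$. If $\varepsilon=2$, it is the zigzag
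$$(x,n)\to(x+1,n+1)\to(x+2,n)\to(x+3,n+1),$$
available when all three edges are open. In both cases the move has excess at most $\varepsilon$ and is available with probability $b$.

Let $\Psi_n(B)$ be the set of endpoints of available cheap moves from $B$. Define
$$D^j_0=H_0,\qquad D^j_{n+1}=\Phi_n(D^j_n)\cup\Psi_n(D^{j-1}_n),$$
omitting the last term for $j=0$. These sets increase with $j$. By Lemma 4, $R_N(\varepsilon k)\ge\max D^k_N$ on $\mathcal G$.

**Independent copies.** Call $j$ *far* at time $n$ if $j=0$ or $\max D^j_n\ge\max D^{j-1}_n+L+3$. Otherwise call it *near*. Far labels have disjoint windows, and for them $D^j_{n+1}=\Phi_n(D^j_n)$.

Let $\zeta^j$ be a buffered process started from $H_0$. At time $n$, it uses the word in the window of $D^j_n$ if $j$ is far, and a fresh independent word otherwise. All these words are i.i.d. Hence the processes $S^j=\max\zeta^j$ are independent copies of $S$, and $\zeta^0=D^0$.

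We will show that, w.o.p., for all $1\le j\le N$ and $s\le t\le N$,
$$\max D^j_t-\max D^j_s\ge S^j_t-S^j_s-\Lambda/b.\tag{3}$$
Since $D^j_s\supseteq D^{j-1}_s$, iterating (3) gives $\max D^k_N\ge\Gamma_k(S)-k\Lambda/b$. Together with (1), this proves the proposition.

**A Lyapunov function.** The point of (3) is that the pushes from cheap moves outweigh the coupling errors made at near times. Fix $j\ge1$ and set
$$X_n=V(D^j_n)-V(D^{j-1}_n)\ge0,\qquad\tau_n=\tau(D^j_n,\zeta^j_n),\qquad\psi(x)=\tfrac\ell2e^{-x/\ell}.$$
With $c_1=p(1-p)/10$ and $\kappa=c_1b/(\ell\tau_*)$, define
$$Z_n=V(\zeta^j_n)-V(D^j_n)-\psi(X_n)+\kappa\tau_n .$$

Condition on everything up to time $n$, and put
$$\begin{aligned}
P&=V(D^j_{n+1})-V(\Phi_nD^j_n),\\
\xi&=V(\zeta^j_{n+1})-V(\zeta^j_n)-V(\Phi_nD^j_n)+V(D^j_n),\\
\eta&=V(\Phi_nD^j_n)-V(\Phi_nD^{j-1}_n)-X_n.
\end{aligned}$$
By Lemma 6, $0\le P\le\ell/2$, while $\xi$ and $\eta$ are centred and bounded by $\ell$. Also $X_n+\eta\ge0$ and $X_{n+1}\le X_n+\eta+P$.

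The function $\psi$ is decreasing and $\frac12$-Lipschitz on $[0,\infty)$, so $\psi(X_{n+1})\ge\psi(X_n+\eta)-P/2$. Put $w=e^{-X_n/\ell}$. Using $e^{-y}\ge1-y+y^2/3$ for $|y|\le1$, we obtain
$$Z_{n+1}-Z_n\le Q:=\xi-\frac P2+w\Big(\frac\eta2-\frac{\eta^2}{6\ell}\Big)+\kappa(\tau_{n+1}-\tau_n),\qquad|Q|\le3\ell.$$
There are three cases.

- *The label $j$ is near.* Then $X_n\le\ell$, so $w\ge1/e$. If the tops of $D^j_n$ and $D^{j-1}_n$ differ, (2) gives $\mathbb E\eta^2\ge4p(1-p)$. If they agree, an available cheap move from the common top ends above $\max\Phi_n(D^j_n)$, so $\mathbb EP\ge2b$ by Lemma 6(c). Either way, $\mathbb EQ\le-2c_1b/\ell+\kappa\tau_*\le-\kappa$.
- *The label is far and $\tau_n>0$.* Then $P=0$, and both shapes use the same word. So $\mathbb E\tau_{n+1}=\tau_n-1$ and $\mathbb EQ\le-\kappa$.
- *The label is far and $\tau_n=0$.* Then $\xi=P=\tau_{n+1}=0$. So $\mathbb EQ^2\le w\,\mathbb E\eta^2=-6\ell\,\mathbb EQ$.

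With $\lambda=\kappa/(9\ell^2)$, all three cases give $\mathbb EQ+\lambda\mathbb EQ^2\le0$. Since $\lambda|Q|\le1$, it follows that $\mathbb Ee^{\lambda Q}\le1$.

Thus $e^{\lambda Z_n}$ is a supermartingale, and
$$\mathbb P\big(Z_t-Z_s>\lambda^{-1}\log^2N\big)\le e^{-\log^2N}.$$
Finally, $\lambda^{-1}\le\Lambda/b$ and $Z_n=S^j_n-\max D^j_n+O(\ell)$. A union bound proves (3). ∎

## 5. Proof of Theorem 1

Fix finitely many pairs $(u_i,y_i)$ and write $x_i=x(u_i)$. Apply Propositions 7 and 8 with $\varepsilon=a$. Then $\beta=0$ and $b$ is a positive constant. The assumption on $k$ gives $\Lambda k=o(\sqrt n\,k^{-1/6})$.

Suppose that $N=n-O(1)$, $j_i=k(u_i)-y_ik^{1/3}+O(1)$ and $x_i'=x_i+O(k)$. Since $2\sqrt{j_i}=2\sqrt{k(u_i)}-(y_i+o(1))k^{-1/6}$, (I3) gives
$$\mathbb P\big(R_N(aj_i)\ge x_i'\ \ \forall i\big)\longrightarrow\Pi(y):=\mathbb P\big(\mathcal A(u_i)\ge y_i\ \ \forall i\big).\tag{4}$$

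Let $\Omega_n$ be the event that all $T(x_i,n)$ are finite. Let $\mathcal E_n\subseteq\Omega_n$ be the event that $T(x_i,n)\le n+a(k(u_i)-y_ik^{1/3})$ for all $i$. We must show that $\mathbb P(\mathcal E_n\mid\Omega_n)\to\Pi(y)$.

Fix an even $M$ and put $N=n-2M$. Let $\Omega_{n,M}$ be the event that the origin and each $(x_i,n)$ are joined to distance $M$ by edges of finite weight. It is independent of the strip between levels $M$ and $n-M$.

The edges of finite weight have a unique infinite cluster. So for large $n$ we have $\Omega_n\subseteq\Omega_{n,M}$, and the difference has probability $o_M(1)$, uniformly in $n$. By the FKG inequality, $\mathbb P(\Omega_n)$ is bounded below.

**Upper bound.** Let $j_i=\lceil k(u_i)-y_ik^{1/3}\rceil$, and choose an even $h=O(k)$ with $h\ge M+a\max_ij_i$.

On $\mathcal E_n$, take a geodesic to $(x_i,n)$. Keep the part from its last visit to level $M$ before its first visit to level $n-M$, up to that first visit. Each discarded part has at most $h$ steps, because every downward step has excess at least $2$. So the front from $H_h\times\{M\}$ with budget $aj_i$ reaches $x_i-h$. By (4) and independence,
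$$\mathbb P(\mathcal E_n)\le\mathbb P(\Omega_{n,M})\,\Pi(y)+o(1).$$

**Lower bound.** Fix $\eta>0$ and let $j_i=\lfloor k(u_i)-(y_i+\eta)k^{1/3}\rfloor$. By (4), with probability $\Pi(y+\eta)+o(1)$, the strip contains for each $i$ a path $\pi_i$ of excess at most $aj_i$ from $H_0\times\{M\}$ to $[x_i,\infty)\times\{n-M\}$.

Let $z\ge0$ be minimal such that an infinite open upward path $\gamma$ starts at $(z,M)$. Let $z_i\le x_i$ be maximal such that an infinite open downward path $\gamma_i$ starts at $(z_i,n-M)$. By (I1), $z$ and $x_i-z_i$ have exponential tails.

Since $(x_i-\alpha n)/\sqrt n\to\infty$, with probability tending to one the right edge started from $H_z\times\{M\}$ ends strictly to the left of $z_i$. In that case $\gamma$ lies strictly to the left of $\gamma_i$ throughout the strip. So $\pi_i$ meets $\gamma$ and afterwards meets $\gamma_i$. Following $\gamma$, then $\pi_i$, then $\gamma_i$ upward gives
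$$T\big((z,M),(z_i,n-M)\big)\le N+aj_i.\tag{5}$$

The passage times from the origin to $(z,M)$, and from $(z_i,n-M)$ to $(x_i,n)$, have laws that do not depend on $n$. They are finite on $\Omega_n$, outside an event of probability $o(1)$. On $\Omega_n$ they are therefore $o(k^{1/3})$ in probability. Hence
$$\mathbb P(\mathcal E_n)\ge\mathbb P(\Omega_{n,M})\,\Pi(y+\eta)-o_M(1)-o(1).$$
Let $n\to\infty$, then $M\to\infty$ and $\eta\to0$. ∎

## 6. Proof of Theorem 2

Let $N=\lceil\delta^{-A}\rceil$ with $A\ge4$, and let $\varepsilon,\beta,b$ be as in Section 4. We prove
$$g(\delta)\le\frac{\varepsilon\delta^2}{4\sigma^2}\Big(1+\frac{\Lambda\delta}b\Big)+\frac CN\qquad\text{if }\Lambda\delta\le b,\tag{6}$$
$$g(\delta)\ge\frac{\varepsilon\delta^2}{4\sigma^2}\Big(1-\Lambda\delta-\frac{\Lambda\beta}\delta\Big).\tag{7}$$

These imply the theorem. Choose the exponent in $\Lambda_\delta$ larger than that in $\Lambda$. In (6), take $\varepsilon=q(\delta\Lambda_\delta)$, so that $b\ge\delta\Lambda_\delta$. In (7), take $\varepsilon=q(\delta/\Lambda_\delta)$, so that $\beta\le\delta/\Lambda_\delta$. Under the gap condition, take $\varepsilon=a$ in both.

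**Proof of (6).** Let $x$ be the first site of level $N$ with $x\ge(\alpha+\delta)N$. Take
$$k=\Big\lceil\frac{\delta^2N}{4\sigma^2}\Big(1+\frac{\Lambda\delta}b\Big)\Big\rceil,$$
with a sufficiently large exponent in $\Lambda$. Proposition 8 and (I3) give $R_N(\varepsilon k)\ge x$ w.o.p.

Since $\delta N\ge N^{3/4}$, the gluing in (5), with $M=0$, also succeeds w.o.p. Its two endpoints lie in the infinite open cluster. Their distances to $0$ and to $(x,N)$ have exponential tails. By (I4) and the Cauchy–Schwarz inequality, the two end connections and the exceptional event contribute $O(1)$ in expectation. Thus
$$\mu(x,N)\le\mathbb ET(0^*,(x,N)^*)\le N+\varepsilon k+C,$$
which gives (6).

**Proof of (7).** Replace $t_e$ by $\min(t_e,3)$. This leaves $\beta$ unchanged and does not increase $g=g(\delta)$, which is now at most $2$.

Fix $\delta$ and let $M\to\infty$. With probability tending to one, there is a path from the origin to some $(x,MN)$ with $x\ge(\alpha+\delta)MN$ and with excess $s\le(g+\varepsilon/N)MN$. Its length is at most $4MN$.

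For $0\le i<M$, let $\pi_i$ be its part from the last visit to level $iN$ before the first visit to level $(i+1)N$, up to that first visit. Let $y_i$ be the starting position of $\pi_i$, let $s_i$ be its excess, and put $k_i=\lceil s_i/\varepsilon\rceil$. The remaining parts of the path each start and end on one level, so their total length is at most $s$.

Call $(y,i)$ *good* if, for every $k\ge0$, the front from $H_y\times\{iN\}$ with budget $\varepsilon k$ advances over $N$ levels by at most
$$\alpha N+2\sigma\sqrt{Nk}+\Lambda(k+\beta N+\sqrt N).$$
For $k>N$ this bound is automatic, since the advance is at most $N+2k$. By Proposition 7 and (I3), a pair is bad with probability at most $N^{-10}$. Pairs with different $i$ are independent.

Let $m=\lceil M/N\rceil$. Consider sequences of $m$ pairs $(y,i)$, with increasing $i$, that can lie on a path from the origin of length at most $4MN$. Their number is at most
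$$\binom Mm2^m\binom{4MN+m}m\le(CN^3)^m.$$
So with probability tending to one, at most $M/N$ of the pairs $(y_i,i)$ are bad. A piece starting at a bad pair advances by at most $N+s_i$.

Add up the advances. The average of the $k_i$ is at most $gN/\varepsilon+2$, so concavity of the square root gives
$$\delta\le2\sigma\sqrt{g/\varepsilon}+\Lambda\big(g/\varepsilon+\beta+N^{-1/2}\big).$$
If $g/\varepsilon\ge\delta^2/(4\sigma^2)$, there is nothing to prove. Otherwise the last term is at most $\Lambda(\delta^2+\beta)$, and (7) follows. ∎

## 7. Proof of Theorem 3

### The drift caused by rare edges

**Lemma 9.** The right derivative $\alpha'$ exists and lies in $[2,\infty)$. Let $\tilde\Phi$ be the buffered dynamics with open-edge density $p+\nu$, where $0\le\nu=O(N^{-1/2})$. There are numbers $\rho_N\to\alpha'$ such that, uniformly in full $B$ and $m\le N$,
$$\mathbb EV(\tilde\Phi^mB)=V(B)+vm+\nu m\rho_N+O\big(\Lambda N^{-1/2}+\Lambda m/N\big).\tag{8}$$

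*Proof.* Expand in the $L+1$ edges of the window:
$$\mathbb EV(\tilde\Phi B)=V(B)+v+\nu\rho(B)+O(\Lambda\nu^2).$$
Here $\rho(B)$ is the sum, over those edges, of the expected gain from opening the edge. It depends only on the shape, and $2\le\rho\le\ell^2$ by Lemma 6.

Any $\lceil\ell\log^2N\rceil$ consecutive words contain an extra open edge with probability at most $\Lambda/\sqrt N$. By Lemma 5, after that many steps the shape is within $\Lambda/\sqrt N$, in total variation, of the stationary shape of $\Phi$. This proves (8), with $\rho_N$ the stationary mean of $\rho$.

Let $\tilde r$ and $\tilde S$ be the true and buffered edges at density $p+\nu$. Since $\mathcal G$ is increasing, Lemma 4 gives $\mathbb E\tilde r_n=\mathbb E\tilde S_n+O(1)$ for $n\le N$, uniformly in $\nu\in[0,1-p]$. Fullness gives $\mathbb E\tilde S_{2n}\ge2\mathbb E\tilde S_n-\ell$. Taking $N=2n$ in these two statements, we get
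$$\mathbb E\tilde r_{2n}\ge2\mathbb E\tilde r_n-C\log^3n\qquad\text{for all large }n.$$
Iterating along $n=2^iN$ and using (I1) gives $\mathbb E\tilde r_N=\alpha(p+\nu)N+O(\Lambda)$.

Now use (8) with $m=N$ and $B=H_0$, both for $\nu$ and for $\nu=0$. We obtain $vN=\alpha N+O(\Lambda)$ and
$$\alpha(p+\nu)-\alpha(p)=\nu\rho_N+O(\Lambda/N).$$
Taking $\nu=N^{-1/2}$ shows that $|\rho_N-\rho_{N'}|\le\Lambda/\sqrt N$ for $N\le N'\le2N$. So $\rho_N$ converges, and its limit is the right derivative. ∎

### Finitely many sticky fronts

Fix $K\in\mathbb N$, $\theta>0$ and $\theta_0\in\{0,\theta\}$. Suppose each edge is independently open with probability $p$, of *type* $i\in\{0,\dots,K\}$ with probability $\nu_i$, and otherwise unusable. Open edges cost $0$ and edges of type $i$ cost $i$. Assume that $\alpha'\sqrt N\,\nu_i/\sigma$ tends to $\theta_0$ for $i=0$, and to $\theta$ for $i\ge1$.

Let $R^k$ be the front at level $N$ for upward paths of total cost at most $k$.

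**Lemma 10.** The vector $\big((R^k-\alpha N)/(\sigma\sqrt N)-\theta_0\big)_{0\le k\le K}$ converges in law to a vector $\Xi^\theta$ whose law depends only on $\theta$ and $K$.

*Proof.* Put $D^k_0=H_0$. Let $D^k_{n+1}$ consist of $\Phi_n(D^k_n)$ and, for each $i\le k$, the endpoints of the type-$i$ edges going up from $D^{k-i}_n$. These sets increase with $k$, and $\max D^k_N=R^k$ on $\mathcal G$.

Let $V^k_n=V(D^k_n)-vn$. Each increment of $V^k$ is a martingale difference plus a nonnegative push, both bounded by $\ell$. A push requires a typed edge in the window, which has conditional probability at most $\Lambda/\sqrt N$.

Let $m=\lfloor N^{1/10}\rfloor$. Call a time $n$ *clean* if, for each $k\ge1$, either $D^k_n=D^{k-1}_n$ or their tops are more than $2\ell m$ apart.

**Step 1: the expected number of unclean times is at most $\Lambda N^{3/5}$.**

Fix $k$. Put $X_n=V^k_n-V^{k-1}_n$, $h=3\ell m$ and $\psi(x)=h^2(e^{-x/h}-1+x/h)$. The function $\psi$ is convex, with $0\le\psi'\le h$ on $[0,\infty)$.

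Let $A_n$ be the event that the two tops are distinct and at most $2\ell m$ apart. By (2), the conditional drift of $\psi(X_n)$ is at least $c\mathbf 1_{A_n}-h\Lambda/\sqrt N$. Also $\mathbb E\psi(X_N)\le h\,\mathbb EX_N\le h\Lambda\sqrt N$. Therefore $\sum_{n<N}\mathbb P(A_n)\le\Lambda N^{3/5}$.

Let $A_n'$ be the event that the tops agree but the sets differ. Sets with the same top read the same word. Hence the bounded nonnegative quantity $\tau(D^k_n,D^{k-1}_n)\mathbf 1\{\text{tops agree}\}$ has conditional drift at most
$$-\mathbf 1_{A_n'}+\tau_*\mathbf 1_{A_n}+\Lambda/\sqrt N.$$
Summing over $n$ gives $\sum_{n<N}\mathbb P(A_n')\le\Lambda N^{3/5}$.

**Step 2: moments over a block.**

Condition on the past at a clean time $n$. Group the labels with equal sets into *clusters*, and let $k_-$ be the lowest label in the cluster of $k$. Write $\Delta^k=V^k_{n+m}-V^k_n$. We claim that, uniformly,
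$$\mathbb E\Delta^k=\frac{\sigma m}{\sqrt N}\big(\theta_0+\theta(k-k_-)+o(1)\big),\qquad\mathbb E\Delta^j\Delta^k=\sigma^2m\big(\mathbf 1\{j_-=k_-\}+o(1)\big).\tag{9}$$

During the block, each cluster depends only on a box of height $m$ and half-width $\ell m$ around its top. These boxes are disjoint, and the contributions of lower clusters fall in the buffer.

If the box contains at most one typed edge, then $D^k$ evolves by $\tilde\Phi$ with $\nu=\sum_{i\le k-k_-}\nu_i$. Two typed edges occur with probability at most $\Lambda m^4/N$, and change the mean by at most $\Lambda m^5/N=o(m/\sqrt N)$. So (8) gives the first formula.

Deleting all typed edges changes the second moments by at most $\Lambda m^4/\sqrt N=o(1)$. After the deletion, the increments are centred, equal within each cluster, and independent between clusters. A full set with top $x$ lies between $H_{x-\ell/2}$ and $H_x$. So the quantile coupling places each increment within $O(\ell)$ of $S_m-vm$, whose $L^2$ norm is $\sigma\sqrt m+O(\Lambda)$. This gives the second formula.

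For an arbitrary block of length at most $m$, clean or not, we have
$$|\mathbb E\Delta^k|\le\Lambda m/\sqrt N,\qquad\mathbb E(\Delta^k)^2\le\Lambda m,\qquad|\Delta^k|\le\Lambda m.\tag{10}$$

**Step 3: a determinantal test function.**

We use a continuum analogue of the determinantal Green function of the generalized TASEP in [DP]. Determinants of this kind go back to Schütz [Sch], and to Warren [W] for reflected Brownian motions.

Take disjoint compact intervals $J_0<\dots<J_K$. Let $\chi_j$ be smooth, equal to $1$ to the left of $J_j$ and to $0$ to its right. Define $\phi_{jj}=\chi_j$, and define $\phi_{ij}$ for the other $i$ by
$$\phi_{i+1,j}'=\phi_{ij}'+\theta\phi_{ij}.\tag{11}$$
We choose the solution vanishing to the right of $J_j$ when $i>j$, and to its left when $i<j$. These functions and their derivatives are bounded at $+\infty$ and grow at most polynomially at $-\infty$. Put
$$\Upsilon(t,x)=\det\big[\mathbb E\,\phi_{ij}(x_i+W(1-t))\big]_{i,j=0}^K .$$
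This function has three properties.

(i) $\partial_t\Upsilon+\frac12\sum_i\partial_i^2\Upsilon=0$, because each row solves the backward heat equation.

(ii) If $i<k$ and $x_i=\dots=x_k$, then $(\partial_i+\theta)\partial_k\Upsilon=0$. To see this, write $\phi_i$ for row $i$; relation (11) is preserved by the heat flow. The operator turns row $i$ into $\phi_{i+1}'$. It turns row $k$ into $\phi_k'=\phi_{i+1}'+\theta(\phi_{i+1}+\dots+\phi_{k-1})$. So the rows are linearly dependent.

(iii) If $x_0\le\dots\le x_K$, then $\Upsilon(1,x)=\prod_j\chi_j(x_j)$. Indeed, take a permutation other than the identity, and let $i$ be the least index that it moves. Let $j>i$ be its image and $i'>i$ its preimage. A nonzero term would require $x_i\ge\min J_j>\max J_i\ge x_{i'}$, which is impossible.

**Step 4: conclusion.**

Put $Y^k_n=V^k_n/(\sigma\sqrt N)-\theta_0n/N$, and Taylor expand $\Upsilon(n/N,Y_n)$ over consecutive blocks of length $m$. By (9), the leading term on a block starting at a clean time is $m/N$ times
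$$\partial_t\Upsilon+\frac12\sum_i\partial_i^2\Upsilon+\sum_{i<k,\ i_-=k_-}(\partial_i+\theta)\partial_k\Upsilon .$$
This vanishes by (i) and (ii).

All the coordinates $Y^k_n$ are at least $(S_n-vn-\ell)/(\sigma\sqrt N)-\theta_0$. So the derivatives of $\Upsilon$ along the process have bounded moments of every order. The errors are then as follows.

- Clean blocks contribute $o(m/N)$ each.
- The Taylor remainders are at most $\Lambda(m/\sqrt N)^3=o(m/N)$ per block.
- The remaining blocks form an expected fraction at most $\Lambda N^{-3/10}$ of all blocks, by Step 1. By (10) and the Cauchy–Schwarz inequality, their total contribution is $o(1)$.

By (iii),
$$\mathbb E\prod_j\chi_j(Y^j_N)\longrightarrow\Upsilon(0,0).$$
The limit depends only on $\theta$ and the $\chi_j$.

The vectors $Y_N$ are tight, by the lower bound above and because (9), (10) and Step 1 bound their means. The products $\prod_j\chi_j$ determine the law of an ordered vector. Since $vN=\alpha N+O(\Lambda)$, the lemma follows. ∎

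### Rounding the weights

Fix $r_1,\dots,r_d>0$ and $\theta>0$. Put $k_j=\lfloor r_j/\theta\rfloor$, $K=\max_jk_j$ and $\varepsilon=\theta\sigma/(f\alpha'\sqrt N)$. The budgets in Theorem 3 tend to zero, so they allow no downward steps.

Round each positive edge excess up to a multiple of $\varepsilon$. This gives the setting of Lemma 10 with $\theta_0=0$. Rounding down gives the setting with $\theta_0=\theta$. The true front lies between the two rounded fronts.

Hence the rescaled fronts at $r_1,\dots,r_d$ are tight, and every subsequential limit lies stochastically between
$$(\Xi^\theta_{k_j})_j\qquad\text{and}\qquad(\Xi^\theta_{k_j}+\theta)_j .\tag{12}$$

### Identification with the generalized TASEP

The argument leading to (12) applies equally to the directed model in which all left-going edges are free and only the right-going edges are random. There all the sets are half-lines and $V$ is the top. If a right-going edge is free with probability $1/2$, then $\alpha=0$, $\sigma=1$ and $\alpha'=2$.

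Give the right-going edges costs $\omega/N$, where $\omega$ is a nonnegative integer with
$$\mathbb P(\omega\ge i)=\tfrac12(1-2/N)^{i-1},\qquad i\ge1.$$
On the scale $N^{-1/2}$ these costs have density $f=1$, which is all that the rounding uses.

Now consider the generalized TASEP with step initial condition $x_n(0)=-n$. In each cluster the first particle jumps with probability $1/2$, and each further particle follows its predecessor with probability $1-2/N$.

Let $J(y,t)$ be the number of particles that have made at least $y$ jumps by time $t$. The particles that have made exactly $y$ jumps form one cluster. Therefore
$$J(y+1,t+1)=\min\big(J(y+1,t)+\omega_{y,t},\ J(y,t)\big),$$
with independent copies $\omega_{y,t}$ of $\omega$. In the coordinate $x=t-2(y-1)$, this is the first-passage recursion of the directed model started from $H_0$. So its front with budget $(n-1)/N$ is exactly $N-2(x_n(N)+n)$.

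The transitional limit theorem [DP, Theorem 3], with their parameters $p=\beta=\frac12$, $\lambda=N/4$ and $\tau_\beta=1$, states that
$$\frac{N-2(x_n(N)+n)}{\sqrt N}\Longrightarrow\mathcal X(r),\qquad n=\lfloor r\sqrt N/2\rfloor,$$
in finite-dimensional distributions. Take $\theta$ so that no $r_j/\theta$ is an integer. Then $(\mathcal X(r_j))_j$ also lies between the two vectors in (12).

Every subsequential limit for the original model therefore lies stochastically between $(\mathcal X(r_j)-\theta)_j$ and $(\mathcal X(r_j)+\theta)_j$. Letting $\theta\downarrow0$ proves Theorem 3. ∎
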